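\documentclass[12pt,twoside]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{enumerate}

\newtheorem{defn}{Definition}[section]
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{remark}[defn]{Remark}
\newtheorem{proposition}[defn]{Proposition}
\newtheorem{maintheorem}{Theorem}
\newtheorem*{conjecture}{Conjecture}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\divisor}{div}

\begin{document}

\title[Smoothings without P-modifications]{Smoothings of rational singularities without P-modifications}
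\author{Claude}
\date{Autonomous unpublished manuscript}

\beg{abstract}
We disprove a 1991 conjecture of Koll\'ar, which asserts that the total space of a smoothing of a rational surface singularity has finitely generated canonical algebra. For quotient singularities, this is the property which exhibits every Milnor fibre as a rational blow-down. Our examples come from arrangements of nine or ten lines in the plane, and include a smoothing component on which the conjecture fails for every smoothing.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

A rational blow-down \cite{fs} removes from a 4-manifold a negative-definite linear plumbing $C_{p,q}$ with boundary $L(p^2,pq-1)$, and glues in a rational homology ball $B_{p,q}$. The problem of recognising which 4-manifolds arise in this way led Khodorovskiy \cite{kho}, Park-Park-Shin \cite{pps} and Owens \cite{owens} to study embeddings of these balls; see \cite{go} for recent work. The second of these papers relies on the birational geometry of complex 3-folds, which enters because $B_{p,q}$ is the Milnor fibre of a $\Q$-Gorenstein smoothing of the singularity $\frac1{p^2}(1,pq-1)$. For one class of 4-manifolds, this geometry solves the recognition problem completely.

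\begin{maintheorem}[Koll\'ar--Shepherd-Barron \cite{ksb}, Behnke--Christophersen \cite{bc}]
\label{thm:ksb}
Every smoothing component of a quotient surface singularity is induced by the $\Q$-Gorenstein deformations of a partial resolution whose singular points all have the form $\frac1{p^2}(1,pq-1)$. In particular, every Milnor fibre is obtained from a resolution by rational blow-downs.
\end{maintheorem}

Theorem \ref{thm:ksb} rests on a finiteness property. By a \emph{smoothing} of a normal surface singularity $X$ we mean a flat deformation $\cX\to(\C,0)$ of $X$ with smooth general fibre. Its \emph{canonical algebra} is the $\cO_{\cX}$-algebra
$$R(\cX)=\bigoplus_{k\ge0}\cO_{\cX}(kK_{\cX}).$$
This is finitely generated if and only if there is a small projective modification $\cY\to\cX$, with $\cY$ normal, such that $K_{\cY}$ is $\Q$-Cartier and relatively ample \cite[Lemma 6.2]{km}. The central fibre of $\cY$ is then called a \emph{P-modification} of $X$, and the Milnor fibre of $\cX$ is a $\Q$-Gorenstein smoothing of it. A P-modification may have bad singularities and need not even be normal, so this is a far-reaching generalisation of rational blow-down. Koll\'ar proposed that it accounts for all smoothings of rational singularities.

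\begin{conjecture}[Koll\'ar {\cite[6.2.1]{kollar}}]
If $\cX$ is a smoothing of a rational surface singularity, then $R(\cX)$ is finitely generated.
\end{conjecture}

It would follow that every smoothing component of a rational singularity is induced by a P-modification, and this weaker statement also goes by the name of Koll\'ar's conjecture; see \cite{stevens2,ps} for background. Beyond quotient singularities, one or other form has been verified by Stevens for rational quadruple points \cite{stevens1}, by Park and Shin for various sandwiched singularities \cite{ps}, and by Jeon and Shin for weighted homogeneous singularities whose resolution graph has $n$ legs and central weight at most $-(n+3)$ \cite{js}. We know of no earlier counterexample to either form.

We show here that both forms are false. Given integers $l_1,\dots,l_n\ge2$, let $\Gamma(l_1,\dots,l_n)$ be the star-shaped graph of rational curves with central weight $-(n+1)$, whose $i$th leg is a chain of $l_i-2$ vertices of weight $-2$. Any normal surface singularity with this resolution graph is rational of multiplicity $n+1$, with reduced fundamental cycle. The family includes the graph of $C_{p,1}$, which is $\Gamma(2,\dots,2,p)$ with $n=p+1$.

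\begin{maintheorem}
\label{thm:nine}
Let $l_1,\dots,l_9\ge8$. Every normal surface singularity with resolution graph $\Gamma(l_1,\dots,l_9)$ has a smoothing whose canonical algebra is not finitely generated.
\end{maintheorem}

One might hope to avoid this by choosing a better smoothing on the same component. The next theorem shows that this is not always possible. For distinct complex numbers $c=(c_1,\dots,c_{10})$, let $X_c$ be the weighted homogeneous singularity with graph
$$\Gamma(6,6,7,7,7,8,8,5,5,4)$$
whose legs meet the central curve at the points $c_i$. Equations for it are given in Section \ref{sec:sing}.

\begin{maintheorem}
\label{thm:component}
Suppose that $c=(1,2,\dots,9,0)$, or that $c$ is very general. Then $X_c$ has a smoothing component $Z$ such that no smoothing induced by an arc in $Z$ has finitely generated canonical algebra. In particular, $Z$ is not induced by any P-modification.
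\end{maintheorem}

In this example the failure of finite generation is forced by the topology of the Milnor fibre.

\begin{maintheorem}
\label{thm:milnor}
Let $c$ be very general, and let $M$ be the Milnor fibre on the component $Z$. No smoothing of $X_c$ whose Milnor fibre is homeomorphic to $M$ has finitely generated canonical algebra.
\end{maintheorem}

We use the description of smoothings by configurations of plane curves, due to de Jong and van Straten \cite{djvs1,djvs2}, in which a line arrangement gives a smoothing of a singularity with graph $\Gamma(l_1,\dots,l_n)$. For seven general lines, $2K_{\cX}$ is trivial. We add two diagonals, after which $2K_{\cX}$ is represented by a nonzero effective divisor. The diagonals are chosen so that six of the nine lines support a nef divisor of square zero on a blow-up of the plane, whose restriction to a cycle of four lines has infinite order. This prevents the ring of functions on the complement of the bicanonical divisor from being finitely generated. A tenth line makes the arrangement rigid once its slopes are fixed, which lets us control a whole component.

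Using a line bundle of infinite order to obstruct finite generation is an idea of Rees \cite{rees} and Zariski \cite{zariski}, and Cutkosky \cite{cutkosky} applied such ideas to divisors on 3-fold singularities. Our contribution is to make the obstruction occur for the canonical class of a smoothing of a rational singularity, and to make it persist on a component. The proof of Theorem \ref{thm:milnor} also uses an argument of N\'emethi and Popescu-Pampu \cite{npp}.

The arrangements are described in Section \ref{sec:lines} and the singularities in Section \ref{sec:sing}, where we reprove the part of the de Jong--van Straten theory that we need. Theorems \ref{thm:nine} and \ref{thm:component} are proved in Section \ref{sec:proofs}, and Theorem \ref{thm:milnor} in Section \ref{sec:milnor}.

\section{Line arrangements and a nef divisor}
\label{sec:lines}

This section contains the plane geometry behind our examples. Let $n$ be $9$ or $10$, and consider lines
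$$L_i=\{v=c_iu+b_i\}\subset\C^2,\qquad 1\le i\le n,$$
with distinct slopes $c_i$. Write $p_{ij}=L_i\cap L_j$, and call the $p_{ij}$ with $1\le i<j\le7$ the \emph{base points}. We say that the arrangement is \emph{admissible} if the following hold.
\begin{enumerate}[(i)]
\item The 21 base points are distinct, and $p_{12}$ is the origin.
\item The base points on $L_8$ are precisely $p_{12}$ and $p_{34}$, and those on $L_9$ are precisely $p_{12}$ and $p_{35}$.
\item If $n=10$, then $L_{10}$ passes through $p_{12}$, $p_{46}$ and $p_{57}$, and hence through no other base point.
\end{enumerate}
For an admissible arrangement and $3\le i\le7$ we have $b_i\ne0$, and we set
$$\alpha_i=\frac{c_8-c_i}{b_i},\qquad\beta_i=\frac{c_9-c_i}{b_i}.$$
In homogeneous coordinates $(u:v:w)$, the line $L_i$ meets $L_8$ at $(1:c_8:\alpha_i)$ and $L_9$ at $(1:c_9:\beta_i)$. Thus the only coincidence among the $\alpha_i$ is $\alpha_3=\alpha_4$, and the only one among the $\beta_i$ is $\beta_3=\beta_5$. Define
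\begin{equation}
\label{eq:rho}
\rho=\frac{r_6}{r_7},\qquad\text{where}\qquad
r_j=\frac{(\alpha_j-\alpha_5)^3(\beta_j-\beta_3)}{(\alpha_j-\alpha_3)(\beta_j-\beta_4)^3}.
\end{equation}
We say that the arrangement is \emph{good} if it is admissible and $\rho$ is not a root of unity.

Given an admissible arrangement, let $S$ be the blow-up of $\PP^2$ at the 21 base points. We write $E_p$ for the exceptional curves and $H$ for the line at infinity, and we keep the name $L_i$ for the strict transforms. The curves $L_1,\dots,L_7$ are disjoint and have square $-5$. The curves $L_8$ and $L_9$ are disjoint and have square $-1$; the first meets $L_5,L_6,L_7$ and the second meets $L_4,L_6,L_7$. If $L_{10}$ is present, the only other $L_i$ it meets is $L_3$. Put
$$P=\sum_i m_iL_i=L_4+L_5+2L_6+2L_7+5L_8+5L_9.$$
The intersections just listed give
$$P\cdot L_i=0\quad\text{for all $i$},\qquad P\cdot H=16.$$
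In particular $P$ is nef. We have $P\sim16H-\sum\mu_pE_p$, where $\mu_p$ is the sum of the $m_i$ over the lines through $p$. The support of $P$ is connected and contains the cycle
$$Q=L_6\cup L_8\cup L_7\cup L_9.$$

\begin{lemma}
\label{lem:order}
For a good arrangement, the line bundle $\cO_S(P)|_Q$ has infinite order.
\end{lemma}

\begin{proof}
The bundle has degree zero on each component of $Q$. It is therefore determined by an element of $\C^*$, found by choosing a nowhere vanishing section on each component and comparing them at the four nodes. On $L_i$, such a section is given by a binary form of degree 16 with a zero of order $\mu_p$ at each base point $p\in L_i$.

Let $\lambda_i=v-c_iu$ for $i=1,2$, and let $\lambda_i=(v-c_iu)/b_i-w$ for $3\le i\le7$. We may take the restrictions of
\begin{align*}
&\lambda_1^{10}\lambda_3^6&&\text{to $L_8$ and to $L_9$},\\
&(\lambda_1\lambda_2\lambda_3)^2(\lambda_4\lambda_5)^3\lambda_7^4&&\text{to $L_6$},\\
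&(\lambda_1\lambda_2\lambda_3)^2(\lambda_4\lambda_5)^3\lambda_6^4&&\text{to $L_7$}.
\end{align*}
Let $j\in\{6,7\}$. At $(1,c_8,\alpha_j)$ the values of $\lambda_1$ and $\lambda_2$ are independent of $j$, and $\lambda_i=\alpha_i-\alpha_j$ for $i\ge3$. Since $\alpha_3=\alpha_4$, the ratio of the section on $L_j$ to the section on $L_8$ at this node is $(\alpha_j-\alpha_5)^3/(\alpha_j-\alpha_3)$, times a factor independent of $j$. In the same way, the ratio at $L_j\cap L_9$ is $(\beta_j-\beta_4)^3/(\beta_j-\beta_3)$, times a factor independent of $j$. Going once around $Q$ we obtain $\rho^{\pm1}$.
\end{proof}

\begin{lemma}
\label{lem:functions}
Suppose the arrangement is good. Let $\psi\ne0$ be a rational function on $S$ with no poles outside $H$ and the $L_i$, and let $\delta\in\Q$ satisfy $\ord_H\psi\ge-\delta$. Then $\delta\ge0$. If $\delta=0$, then $\psi$ is regular at every point of $Q$.
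\end{lemma}

\begin{proof}
Write
$$\divisor\psi+\delta H=G+\sum_ik_iL_i,$$
where the $k_i$ are integers and $G$ is an effective $\Q$-divisor containing none of the $L_i$. Intersecting with $P$ gives $16\delta=P\cdot G\ge0$.

If $\delta=0$ then $G$ is disjoint from the support of $P$, as are those $L_i$ which are not components of $P$. Near this support we therefore have $\divisor\psi=\sum_{i=4}^9k_iL_i$, and this sum is orthogonal to $L_4,\dots,L_9$. Solving these six linear equations shows that it equals $k_4P$. Thus $\cO_S(k_4P)$ is trivial near $Q$, and $k_4=0$ by Lemma \ref{lem:order}.
\end{proof}

It remains to find good arrangements. Given ten distinct slopes $c$, let $\cA(c)$ be the arrangement in which $L_1,L_2,L_8,L_9,L_{10}$ pass through the origin, $b_3=1$, and the remaining lines are determined in turn by
\begin{equation}
\label{eq:build}
\begin{aligned}
L_3\cap L_8&\in L_4,&\qquad L_3\cap L_9&\in L_5,\\
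L_4\cap L_{10}&\in L_6,&\qquad L_5\cap L_{10}&\in L_7.
\end{aligned}
\end{equation}

\begin{lemma}
\label{lem:exist}
Any nine distinct complex numbers, suitably ordered, are the slopes of a good arrangement of nine lines. The arrangement $\cA(c)$ is good for $c=(1,2,\dots,9,0)$ and for very general $c$.
\end{lemma}

\begin{proof}
For the first statement, label any five of the numbers $c_3$, $c_4$, $c_5$, $c_8$, $c_9$. Take $L_8$ and $L_9$ through the origin, set $b_3=1$, and define $L_4$ and $L_5$ by \eqref{eq:build}. Then $L_3,L_4,L_5$ miss the origin and form a triangle, with one vertex on $L_8$, one on $L_9$, and the third vertex $p_{45}$ on neither. From the four remaining numbers choose $c_1$ and $c_2$ so that the corresponding lines through the origin miss $p_{45}$. For general $b_7$ the arrangement is then admissible for all but finitely many $b_6$.

As a function of $b_6$, the quantity $r_6$ has a pole where $\alpha_6=\alpha_3$. Indeed at this value $\alpha_6\ne\alpha_5$, and $\beta_6\ne\beta_3$ because $L_6\ne L_3$. Hence $\rho$ is nonconstant, and all but countably many values of $b_6$ give a good arrangement.

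Now let $c=(1,2,\dots,9,0)$. After a dilation, which does not change $\rho$, the intercepts of $\cA(c)$ are
$$(b_3,\dots,b_7)=(15,12,10,8,14).$$
The points $p_{ij}$ with $3\le i<j\le7$, in lexicographic order, have
$$v/u=8,\ 9,\ -12,\ 63,\ 10,\ 0,\ -14,\ \tfrac{15}4,\ 0,\ \tfrac{21}2,$$
with $p_{46}=(-3,0)$ and $p_{57}=(-2,0)$. It follows that the arrangement is admissible. We have
$$(\alpha_3,\dots,\alpha_7)=\left(\tfrac13,\tfrac13,\tfrac3{10},\tfrac19,\tfrac1{14}\right),\qquad
(\beta_3,\dots,\beta_7)=\left(\tfrac25,\tfrac5{12},\tfrac25,\tfrac16,\tfrac17\right),$$
and so
$$r_6=\frac{21}{20}\left(\frac{34}{45}\right)^3,\qquad r_7=\frac{54}{55}\left(\frac{96}{115}\right)^3.$$
Thus $\rho$ is a positive rational number other than $1$, and the arrangement is good.

Finally, $\cA(c)$ is admissible for $c$ in a Zariski open subset of $\C^{10}$, on which $\rho$ is a regular function. The example shows that this set is nonempty and that each equation $\rho^k=1$, with $k\ge1$, defines a proper closed subset of it.
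\end{proof}

When $\cA(c)$ is admissible it has 28 intersection points: one quintuple point, four triple points and 23 double points. The numbers of these on $L_1,\dots,L_{10}$ are
\begin{equation}
\label{eq:counts}
6,\ 6,\ 7,\ 7,\ 7,\ 8,\ 8,\ 5,\ 5,\ 4.
\end{equation}

\section{Plane curves and rational singularities}
\label{sec:sing}

We next give equations for the singularities with graph $\Gamma(l_1,\dots,l_n)$ and for all of their deformations, and then describe the canonical algebra. Lemmas \ref{lem:flat} and \ref{lem:versal} are special cases of results in \cite{spivakovsky,djvs1,djvs2}; we include proofs in the form we shall use.

Fix $n\ge2$ and $l_1,\dots,l_n\ge2$. Let $(T,0)$ be a germ of a complex space, and let $\Lambda=\cO_T\{x\}$ be the local ring of $T\times\C$. A \emph{system} over $T$ consists of elements $f_i,g_i\in\Lambda$, for $1\le i\le n$, such that
\begin{enumerate}[(i)]
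\item over $0\in T$ we have $g_i=x^{l_i}$ and $f_i=c_ix+O(x^2)$, with the $c_i$ distinct;
\item $f_i-f_j$ divides $g_i$ whenever $i\ne j$.
\end{enumerate}
By Weierstrass preparation, $f_i-f_j$ is a unit times $x-\xi_{ij}$ for a unique $\xi_{ij}$ in the maximal ideal of $\cO_T$, and $g_i$ is a unit times a monic polynomial of degree $l_i$. Condition (ii) says that each $\xi_{ij}$ is a root of this polynomial.

Put $F_i=y-f_i$, and let $B$ be the quotient of $\Lambda[y,z_1,\dots,z_n]$ by the relations
\begin{equation}
\label{eq:system}
F_iz_i=g_i,\qquad z_iz_j=\frac{g_j}{f_i-f_j}\,z_i-\frac{g_i}{f_i-f_j}\,z_j\quad(i\ne j).
\end{equation}
The same equations define a germ $\cX\subset T\times\C^{n+2}$ at the origin. We write $X$ for its fibre over $0\in T$.

\begin{lemma}
\label{lem:flat}
If $T$ is smooth, then $B$ is a domain and is free over $\Lambda$ with basis $1,y^k,z_i^k$ $(k\ge1)$. In particular $\cX\to T$ is flat. The germ $X$ is a normal surface singularity with resolution graph $\Gamma(l_1,\dots,l_n)$, and every normal surface singularity with this graph arises from a system over a point.
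\end{lemma}

\begin{proof}
The relations express each product of two distinct variables as a polynomial of degree at most one, so the given monomials span $B$. The substitution $z_i=g_i/F_i$ satisfies \eqref{eq:system}, and takes these monomials to rational functions of $y$ which are linearly independent over the fraction field of $\Lambda$. This proves the first two statements.

Now let $T$ be a point. The divisor $x=0$ on $X$ is the reduced union of the coordinate axes in $\C^{n+1}$. So $X$ is Cohen-Macaulay, and is smooth along this divisor away from the origin. Where $x\ne0$, the equations define the complement of the curves $F_i=0$ in the plane. Hence $X$ has an isolated singularity and is normal.

Blow up the origin of the plane, and then for each $i$ blow up a further $l_i-1$ times along the strict transform of $F_i=0$. The exceptional set is a configuration with graph $\Gamma(l_1,\dots,l_n)$, together with a $(-1)$-curve at the end of each leg. The function $z_i=x^{l_i}/F_i$ vanishes on this configuration. Its only pole is along the $i$th strict transform, which is disjoint from its zeros. Thus $(x,y,z_1,\dots,z_n)$ maps the complement of the strict transforms properly and birationally onto the surface \eqref{eq:system}, and contracts exactly this configuration.

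Conversely, given the resolution of any singularity with this graph, plumb a $(-1)$-curve onto the end of each leg as in \cite{spivakovsky}. The enlarged configuration blows down to a smooth point. Small disks transverse to the $(-1)$-curves become smooth branches with distinct tangents, which we may write as $y=f_i(x)$. The previous paragraph then recovers the given singularity.
\end{proof}

The singularity $X_c$ of the introduction is given by \eqref{eq:system} with $f_i=c_ix$ and $g_i=x^{l_i}$, where the $l_i$ are the numbers \eqref{eq:counts}.

\begin{lemma}
\label{lem:versal}
Let $\cX\to T$ be a flat deformation whose restriction to a closed subgerm $T'\subset T$ is given by a system. Then this system extends to a system over $T$ which gives $\cX$.
\end{lemma}

\begin{proof}
Extend the function $x$ to $\cX$. The map $\cX\to T\times\C$ is then a flat deformation of the union $Y$ of the coordinate axes in $\C^{n+1}$. Write $z_0=y$. We say that a flat deformation of $Y$ over a local algebra $R$ is in \emph{normal form} if it is defined by equations
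$$Q_{ij}:=z_iz_j-a_{ij}z_i-a_{ji}z_j-e_{ij}=0\qquad(0\le i,j\le n,\ i\ne j),$$
with $a_{ij}$ and $e_{ij}=e_{ji}$ in the maximal ideal $\fm_R$. The equations \eqref{eq:system} have this form.

We claim that a normal form over a quotient of $R$ always extends over $R$. Equivalently, the family defined by the $Q_{ij}$ is versal, when taken over the largest subgerm of the space of coefficients over which it is flat. A formally versal deformation of an isolated singularity is versal \cite{flenner}. It therefore suffices to take $R$ Artinian, and to extend from $R/(\tau)$ to $R$, where $\fm_R\tau=0$.

Lift the coordinates and the coefficients arbitrarily. On the deformation we then have $Q_{ij}=\tau h_{ij}$ for some $h_{ij}\in\cO_Y$. For distinct $i,j,k$, the polynomial $z_kQ_{ij}-z_iQ_{jk}$ is an $\fm_R$-linear combination of $Q_{ij},Q_{jk},Q_{ik}$ plus a polynomial of degree at most one. By flatness the coefficients of the latter are multiples of $\tau$, and $z_kh_{ij}-z_ih_{jk}$ has degree at most one in $\cO_Y$. So $h_{ij}$ is constant on the $k$th axis. Modulo the span of $1,z_i,z_j$ we therefore have
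$$h_{ij}\equiv z_i\,\theta_{ij}(z_i)+z_j\,\theta_{ji}(z_j),$$
where the $\theta_{ij}$ are power series without constant term. Replacing each $z_j$ by $z_j-\tau\sum_{i\ne j}\theta_{ij}(z_i)$ removes these terms, and what remains is absorbed into the coefficients of $Q_{ij}$. This proves the claim.

Apply the claim with $R=\Lambda$, and replace $z_i$ by $z_i-a_{0i}$ for $i\ge1$. This changes nothing over $T'$, preserves the normal form, and turns $Q_{0i}$ into $F_iz_i-g_i$ for some $f_i,g_i\in\Lambda$. For $i,j\ge1$, multiplying $Q_{ij}$ by $F_iF_j$ gives
$$g_ig_j=a_{ij}g_iF_j+a_{ji}g_jF_i+e_{ij}F_iF_j.$$
By flatness $1,y,y^2$ are linearly independent over $\Lambda$, so this is an identity of polynomials in $y$. Its leading coefficient gives $e_{ij}=0$. Setting $y=f_i$ and cancelling the nonzerodivisor $g_i$ gives $g_j=a_{ij}(f_i-f_j)$. Thus we have a system, and its equations are the $Q_{ij}$.
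\end{proof}

For the rest of this section $T$ is a disk with coordinate $t$, so that $\Lambda=\C\{x,t\}$. We call a system \emph{split} if each $g_i$ has $l_i$ distinct roots in $t\,\C\{t\}$. Let $C_i$ be the surface $F_i=0$ in $(x,y,t)$-space. Each root $\xi$ of $g_i$ gives a \emph{marked curve}
$$\gamma=\{x=\xi(t),\ y=f_i(\xi(t),t)\}\subset C_i.$$
By condition (ii), any two of the $C_i$ meet transversely along a marked curve, and the marked curves on $C_i$ are exactly those given by the roots of $g_i$. We write $\ord_\gamma$ for the order of vanishing at the generic point of $\gamma$. Put $F=F_1\cdots F_n$, let $\fm\subset B$ be the maximal ideal of the origin, and define
$$\Omega_k=\{\varphi\in\Lambda[y][F^{-1}]\ :\ \ord_\gamma\varphi\ge-k\text{ for every marked curve }\gamma\}.$$

\begin{lemma}
\label{lem:canonical}
A split system defines a smoothing $\cX$ of $X$. Its canonical algebra is finitely generated if and only if $\bigoplus_{k\ge0}(\Omega_k)_\fm$ is a finitely generated $B_\fm$-algebra.
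\end{lemma}

\begin{proof}
Let $D$ be the complement of the closed point in $\Spec\Lambda$. Blow up $\PP^1\times D$, with fibre coordinate $y$, along the marked curves, which are disjoint there. Let $E_\gamma$ be the exceptional divisors. The result is a family of nodal curves of genus zero over $D$. The locus $y=\infty$ and the strict transforms of the $C_i$ are disjoint sections, which between them meet every component of every fibre. Their complement $W$ is therefore affine over $D$.

Each of the functions $y$ and $z_i=g_i/F_i$ has a simple pole along the corresponding section, no other pole, and no zero meeting that section. By subtracting polar parts, we see that locally on $D$ the functions on $W$ are spanned by $1,y^k,z_i^k$. So $W$ is the part of $\Spec B$ lying over $D$. In particular the general fibre of $t$ is smooth.

The complement of $W$ in $\Spec B$ has codimension two. The ring $B_\fm$ is Cohen-Macaulay and regular in codimension one, hence normal. By the formula for the canonical class of a blow-up, $\sum E_\gamma$ is a canonical divisor on $W$. Removing the $E_\gamma$ from $W$ leaves $\Spec\Lambda[y][F^{-1}]$, up to a subset of codimension two. Hence $\Omega_k=H^0(W,kK_W)$, and $\bigoplus(\Omega_k)_\fm$ is the canonical algebra of $B_\fm$.

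Finally, $B_\fm$ and $\cO_{\cX}$ have the same completion. Canonical modules and their reflexive powers commute with completion, and finite generation is unaffected by faithfully flat extension.
\end{proof}

For example, three lines forming a triangle give a split system with $n=3$ and all $l_i=2$. Here $F_1F_2F_3$ has divisor $2\sum E_\gamma$, so $2K_{\cX}$ is trivial. This is the smoothing with Milnor fibre $B_{2,1}$.

\section{Infinite generation via leading terms}
\label{sec:proofs}

We now combine the previous two sections to prove Theorems \ref{thm:nine} and \ref{thm:component}.

Consider a system over a disk. Suppose that for some integer $e\ge1$, the condition
\begin{equation}
\label{eq:lead}
f_i(0,t)=b_it^e+O(t^{e+1})
\end{equation}
holds for two indices $i$ and $j$. Let $p$ be the intersection of the corresponding lines $L_i$ and $L_j$. Then $C_i\cap C_j$ is a curve of the form
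\begin{equation}
\label{eq:curve}
(x,y)=t^ep+O(t^{e+1}).
\end{equation}
If a third surface $C_k$ contains this curve, then \eqref{eq:lead} also holds for $k$, where $b_k$ is the intercept of the line of slope $c_k$ through $p$.

We say that a system has \emph{limit} the arrangement $L_1,\dots,L_n$ if \eqref{eq:lead} holds for all $i$ with the same $e$, and if, whenever some of the lines are concurrent, the corresponding surfaces contain a common curve. Each intersection point $p$ of the arrangement then determines a curve $\gamma_p$ of the form \eqref{eq:curve}, which lies on $C_i$ if and only if $p\in L_i$.

\begin{proposition}
\label{prop:main}
If a split system has a good arrangement as its limit, then the canonical algebra of the resulting smoothing is not finitely generated.
\end{proposition}

\begin{proof}
Let $\Phi=F_1\cdots F_7$. We have $\ord_\gamma\Phi=2$ if $\gamma=\gamma_p$ for a base point $p$, and $\ord_\gamma\Phi\le1$ for every other marked curve. It follows that $\bigcup_k\Phi^k\Omega_{2k}$ is the ring
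$$\cN=\{\psi\in\Lambda[y][F^{-1}]\ :\ \ord_{\gamma_p}\psi\ge0\text{ for every base point }p\}.$$
Suppose that the canonical algebra is finitely generated. By Lemma \ref{lem:canonical}, so are $\bigoplus(\Omega_k)_\fm$ and its Veronese subalgebra $\bigoplus(\Omega_{2k})_\fm$. Hence there are $\psi_1,\dots,\psi_d\in\cN$ with
\begin{equation}
\label{eq:fg}
\cN\subset B_\fm[\psi_1,\dots,\psi_d].
\end{equation}
We will find a valuation which is nonnegative on the right hand side but not on the left.

\smallskip
\emph{Step 1: leading terms.}
Substitute $x=t^eu$ and $y=t^ev$. Any nonzero $\psi\in\Lambda[y][F^{-1}]$ then has an expansion
$$\psi=t^{\nu(\psi)}\left(\bar\psi(u,v)+O(t)\right),$$
where $\nu(\psi)$ is an integer and $\bar\psi$ is a nonzero rational function. If $h\in\Lambda[y]$, then $\bar h$ is a polynomial of degree at most $\nu(h)/e$. We have $\nu(F_i)=e$ and $\bar F_i=v-c_iu-b_i$.

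Suppose $h\in\Lambda[y]$ has $\ord_{\gamma_p}h\ge k$. Then the partial derivatives of $t^{-\nu(h)}h$ in $u$ and $v$ of order less than $k$ vanish along $\gamma_p$, which in these coordinates is a curve $(u,v)=p+O(t)$. Setting $t=0$ shows that $\bar h$ has multiplicity at least $k$ at $p$.

Now write a nonzero $\psi\in\cN$ as $h/F^k$. The order of $F$ along $\gamma_p$ equals the multiplicity of $\bar F$ at $p$. So $\bar\psi$, regarded as a function on $S$, has no pole along any $E_p$. Its poles lie on $H$ and the $L_i$, and $\ord_H\bar\psi\ge-\nu(\psi)/e$. Let $q$ be the point $L_6\cap L_8$ of $Q$, which lies on no other line. Lemma \ref{lem:functions} gives
\begin{equation}
\label{eq:dichotomy}
\nu(\psi)>0,\qquad\text{or}\qquad\nu(\psi)=0\text{ and $\bar\psi$ is regular at $q$}.
\end{equation}

\smallskip
\emph{Step 2: the valuation.}
The functions $t$, $U=t^{-e}F_6$ and $V=t^{-e}F_8$ are coordinates on $(u,v,t)$-space at the point $(q,0)$, and $t^{-e}F_i$ is a unit there for $i\ne6,8$. This gives an embedding
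$$\Lambda[y][F^{-1}]\subset\C[[t,U,V]][(tUV)^{-1}].$$
For $\eps>0$, let $\nu_\eps$ be the monomial valuation in which $t,U,V$ have weights $1,\eps,\eps$. In the expansion of any given $\psi$, the exponents of $U$ and $V$ are bounded below. So if $\nu(\psi)>0$, then $\nu_\eps(\psi)>0$ for all small $\eps$. In the second case of \eqref{eq:dichotomy}, the terms not involving $t$ have nonnegative exponents, and so $\nu_\eps(\psi)\ge0$ for all small $\eps$.

Each line contains at least two intersection points, so $\nu(g_i)\ge2e$ and $\nu(z_i)>0$. We may therefore fix $\eps>0$ such that $\nu_\eps(z_i)>0$ for all $i$ and $\nu_\eps(\psi_j)\ge0$ for all $j$. The valuation $\nu_\eps$ is also positive on $y$ and on the maximal ideal of $\Lambda$. It is thus positive on $\fm$, zero on $B\setminus\fm$, and nonnegative on $B_\fm$. By \eqref{eq:fg},
\begin{equation}
\label{eq:nonneg}
\nu_\eps(\psi)\ge0\qquad\text{for all }\psi\in\cN.
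\end{equation}

\smallskip
\emph{Step 3: an element of negative value.}
In the coordinates $(u,v)$, the curves $\gamma_p$ for the base points $p$ are 21 disjoint sections of the projective plane over $\C\{t\}$. Let $\cS$ be the blow-up along these sections. Its closed fibre is $S$, and the classes $H$ and $E_p$ extend to it.

Fix an ample class $A=aH-\sum a_pE_p$ on $S$, and choose an integer $s$ with $7s\eps>ea$. Since $P$ is nef, the class
$$sP+A=(16s+a)H-\sum_p(s\mu_p+a_p)E_p$$
is ample on $S$. By openness of ampleness it is ample on $\cS$, so some multiple $r(sP+A)$ with $r\ge1$ has a section on $\cS$ which does not vanish at $q\in S$. This section is a polynomial $h'\in\C\{t\}[u,v]$ of degree at most $r(16s+a)$, which is a unit at $(q,0)$ and vanishes to order at least $rs\mu_p$ along $\gamma_p$ for each base point $p$. Therefore
$$h=t^{er(16s+a)}\,h'(t^{-e}x,t^{-e}y)$$
lies in $\Lambda[y]$, and
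$$\psi=h\Big/\prod_iF_i^{\,rsm_i}$$
lies in $\cN$. Since $\sum m_i=16$, $m_6=2$ and $m_8=5$, the element $\psi$ is a unit of $\C[[t,U,V]]$ times $t^{era}U^{-2rs}V^{-5rs}$. Hence
$$\nu_\eps(\psi)=r(ea-7s\eps)<0,$$
which contradicts \eqref{eq:nonneg}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nine}]
By Lemma \ref{lem:flat} the singularity is given by a system over a point, with functions $f_i(x)=c_ix+O(x^2)$. By Lemma \ref{lem:exist} we may reorder these so that the $c_i$ are the slopes of a good arrangement. Let $b_i$ be its intercepts.

For $i\ne4,5$ put $f_i(x,t)=f_i(x)+b_it$. Then $C_1,C_2,C_8,C_9$ all contain the curve $x=y=0$. Define $f_4(x,t)$ and $f_5(x,t)$ by adding to $f_4(x)$ and $f_5(x)$ the unique functions of $t$ for which $C_4$ contains $C_3\cap C_8$ and $C_5$ contains $C_3\cap C_9$. Then \eqref{eq:lead} holds for all $i$, with $e=1$.

For each $i$ there are at most eight distinct series $\xi_{ij}$. As $l_i\ge8$, we may choose a monic polynomial $g_i$ of degree $l_i$ with distinct roots in $t\,\C\{t\}$ which include all of them. We obtain a split system whose limit is the given good arrangement, and Proposition \ref{prop:main} applies.
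\end{proof}

We turn to the singularity $X_c$, assuming that $\cA(c)$ is admissible. A system with central fibre $X_c$, over any base $T$, is said to have \emph{type $\cA(c)$} if there are elements $\xi_p\in\cO_T$, one for each intersection point $p$ of $\cA(c)$, such that
$$\xi_{ij}=\xi_p\quad\text{when }p=L_i\cap L_j,\qquad g_i=(\text{unit})\cdot\prod_{p\in L_i}(x-\xi_p).$$
We do not require the $\xi_p$ to be distinct, so this property is preserved by any base change.

\begin{lemma}
\label{lem:rigid}
If $\cA(c)$ is good, then no smoothing given by a system of type $\cA(c)$ has finitely generated canonical algebra.
\end{lemma}

\begin{proof}
Translating $x$ and $y$ by functions of $t$, we may assume that $C_1$, $C_2$, $C_8$, $C_9$, $C_{10}$ contain the curve $x=y=0$. Suppose $C_3$ contains it too. Following the steps in \eqref{eq:build}, we see that all the $C_i$ do, so that every $\xi_p$ is zero. The equations \eqref{eq:system} then have no constant or linear terms in $x,y,z_1,\dots,z_n$, and every fibre is singular.

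For a smoothing we therefore have $f_3(0,t)\ne0$. After rescaling $t$, we may write $f_3(0,t)=t^e+O(t^{e+1})$. Following \eqref{eq:build} again, we find that \eqref{eq:lead} holds for every $i$, where the $b_i$ are the intercepts of $\cA(c)$. So the system has limit $\cA(c)$. It is split by \eqref{eq:curve}, since distinct points of $L_i$ have distinct $u$-coordinates. Now apply Proposition \ref{prop:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:component}]
The arrangement $\cA(c)$ is good by Lemma \ref{lem:exist}. Let $u_p$ denote the $u$-coordinate of an intersection point $p$. By \eqref{eq:counts}, the functions
\begin{equation}
\label{eq:cone}
f_i=c_ix+b_it,\qquad g_i=\prod_{p\in L_i}(x-u_pt)
\end{equation}
form a split system with central fibre $X_c$. The resulting smoothing is induced by an arc $\kappa\colon\Delta\to T$, where $\Delta$ is a disk germ and $T$ is the base of the semiuniversal deformation of $X_c$. Let $Z$ be a reduced irreducible component of $T$ containing this arc. It is a smoothing component.

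Pull the semiuniversal deformation back to $Z\times\Delta$. Over the graph of $\kappa$ it is given by \eqref{eq:cone}, and by Lemma \ref{lem:versal} this system extends over $Z\times\Delta$. Fix $i$. The $\xi_{ij}$ are roots of a monic polynomial of degree $l_i$ over the domain $\cO_{Z\times\Delta}$, so at most $l_i$ of them are distinct. On the graph of $\kappa$, exactly $l_i$ of them are distinct. Hence any two which agree on the graph agree identically, and they are all the roots of $g_i$.

The extended system thus has type $\cA(c)$, and so does its pullback to any arc in $Z\times\{0\}$. The theorem follows from Lemma \ref{lem:rigid}.
\end{proof}

\section{Milnor fibres}
\label{sec:milnor}

In this last section we show that the type of a system can be read off from its Milnor fibre. We cap the fibre off and use the intersection lattice, following N\'emethi and Popescu-Pampu \cite{npp}.

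Consider a split system with central fibre $X_c$, having $N$ marked curves. Since $X_c$ is weighted homogeneous, its intersection with the region
$$|x|^2+|y|^2\le\delta,\qquad|z_i|\le R\quad(1\le i\le10)$$
is a cone on its boundary. Take $\delta$ small and $R$ large, and then $t\ne0$ sufficiently small. The fibre over $t$ meets this region in the Milnor fibre $M$. By the proof of Lemma \ref{lem:canonical}, $M$ is obtained from a 4-ball by blowing up the $N$ marked points and removing the sets $|z_i|>R$. These sets are disjoint tubular neighbourhoods of the strict transforms of the disks $F_i=0$; compare \cite{djvs2}.

Adding a second 4-ball to the blown-up ball gives a decomposition
$$N\,\overline{\CP^2}=M\cup U.$$
Here $U$ consists of a 4-ball and ten 2-handles attached along fibres of a Hopf fibration. The handles give classes $\sigma_i\in H_2(U)$ with $\sigma_i^2=-l_i$ and $\sigma_i\cdot\sigma_j=-1$ for $i\ne j$, so $U$ does not depend on the system. If $E_\gamma$ is the exceptional class of a marked curve $\gamma$, then $\sigma_i\cdot E_\gamma$ is $1$ if $\gamma\subset C_i$ and $0$ otherwise. We call this array the \emph{incidence matrix}. For the system \eqref{eq:cone} it is the incidence matrix of $\cA(c)$, and $b_2(M)=28-10=18$.

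\begin{lemma}
\label{lem:incidence}
If two split systems with central fibre $X_c$ have homeomorphic Milnor fibres, then their incidence matrices agree up to permutations of the rows and columns.
\end{lemma}

\begin{proof}
Let $\phi\colon M\to M'$ be a homeomorphism. The boundary $\partial U$ is a rational homology sphere, Seifert fibred over $S^2$. Its ten exceptional fibres are the belt circles of the handles, and they have multiplicities $l_i-1$. By Waldhausen's theorem \cite{waldhausen}, every self-homeomorphism of such a manifold is isotopic to one which preserves the fibration. As the Euler number is nonzero, $\phi$ preserves orientation. Moreover it acts on the homology classes of the belt circles by a permutation $\pi$ with $l_{\pi(i)}=l_i$, followed by an overall sign. The same signed permutation of the handles defines an isometry $\pm\pi$ of $H_2(U)$, and acts on the basis of $H_2(U,\partial U)$ given by the cocores.

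Since $H_2(\partial U)=0$, we may identify $H_2(M\cup U)$ with the kernel of the boundary map
$$H_2(M,\partial M)\oplus H_2(U,\partial U)\to H_1(\partial U),$$
and likewise for $M'$. The maps $\phi_*$ and $\pm\pi$ agree on $H_1(\partial U)$, which is generated by the belt circles. Together they therefore give an isometry $H_2(M\cup U)\to H_2(M'\cup U)$ taking $\sigma_i$ to $\pm\sigma_{\pi(i)}$. An isometry of definite diagonal lattices permutes the exceptional classes up to sign. As the entries of both matrices are $0$ or $1$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:milnor}]
Since $c$ is very general, we may assume that $\cA(c')$ is good for every reordering $c'$ of $c$. Let $\cX$ be a smoothing of $X_c$ whose Milnor fibre is homeomorphic to $M$. By Lemma \ref{lem:versal}, it is given by a system.

After a finite base change, which does not affect the Milnor fibre, each $g_i$ is a unit times a product of linear factors. Its roots consist of one copy of each of the distinct series $\xi_{ij}$, and possibly some further roots, which we call free. Adding an independent parameter to each free root gives a system over a smooth base. The smooth fibres of this deformation lie over a connected open set, so their Milnor fibres are all diffeomorphic. We may thus move the free roots so as to obtain a split system with the same Milnor fibre. In it, each free root gives a marked curve lying on only one of the $C_i$.

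By Lemma \ref{lem:incidence}, the incidence matrix of this split system is that of $\cA(c)$, up to permutations. Every column of that matrix has at least two nonzero entries, so there were no free roots. It follows that, after relabelling, the original system has type $\cA(c')$ for some reordering $c'$ of $c$. By Lemma \ref{lem:rigid}, the algebra $R(\cX)$ is not finitely generated.
\end{proof}

\begin{remark}
The singularities in Theorem \ref{thm:nine} have multiplicity ten. We do not know the least multiplicity for which the conjecture fails.
\end{remark}

\end{document}
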